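\documentclass{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Eh}{\widehat{E}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\tors}{tors}

\begin{document}

\title{Elliptic curves of $2$-adic analytic rank two, three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

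\maketitle

Let $E$ be an elliptic curve over $\Q$ of conductor $N$ and Mordell--Weil
rank $r$. Let $p$ be a prime of good ordinary reduction, let $\alpha$ be the
unit root of Frobenius at $p$, and let $L_p(E,s)$ be the $p$-adic
$L$-function of $E$. The $p$-adic Birch and Swinnerton-Dyer conjecture of
Mazur, Tate and Teitelbaum \cite{MTT} asserts that $L_p(E,s)$ vanishes to
order exactly $r$ at $s=1$ and that
\begin{equation} \label{eq:bsd}
\frac{L_p^{(r)}(E,1)}{r!} = (1-\alpha^{-1})^2 \cdot
\frac{\#\Sha(E) \cdot \Reg_p(E) \cdot \prod_\ell c_\ell}
{(\# E(\Q)_{\tors})^2};
\end{equation}
here $\Reg_p(E)$ is the discriminant of the canonical $p$-adic height
pairing and the $c_\ell$ are the Tamagawa numbers. We prove the first
assertion, and the second up to a unit, for $p=2$ and infinitely many curves
of each of the ranks two, three and four.

\begin{mthm} \label{mt1}
Let $r \in \{2,3,4\}$. There are infinitely many elliptic curves $E$ over
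$\Q$, with distinct $j$-invariants and with good ordinary reduction at $2$,
such that:
\begin{enumerate}
\item $E(\Q)$ has rank $r$ and $\Sha(E)[2^\infty]=0$;
\item $\ord_{s=1} L_2(E,s) = r$;
\item $\Reg_2(E) \neq 0$, and (\ref{eq:bsd}), with $\Sha(E)[2^\infty]$ in
place of $\Sha(E)$, holds up to a factor in $\Z_2^\times$.
\end{enumerate}
\end{mthm}

The theorem is unconditional, and (3) includes Schneider's conjecture on the
non-degeneracy of the $2$-adic height for these curves. We do not determine
the unit in (3), and we prove nothing about odd $p$ or about the odd part of
$\Sha(E)$.

Our curves all have the form
\begin{equation} \label{eq:E}
y^2+xy = x^3+\tfrac{a-1}{4}x^2+bx, \qquad
a \equiv 1 \!\!\!\pmod 4, \quad b \text{ odd}, \quad a^2<64b.
\end{equation}
For $r=2$, for instance, we take $a=-5n^2(4m-n^4)$ and $b=m(4m-n^4)^2$,
where $m$, $4m-n^4$ and $64m-25n^4$ are primes and $m,n$ satisfy certain
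congruences. The upper bound in (2) comes from a closed formula for the
Iwasawa invariants of the power series $\cL_E$ defined by
$L_2(E,s)=\cL_E(5^{s-1}-1)$. For an odd prime $\ell$ let
$s_\ell = 2^{\ord_2(\ell^2-1)-3}$ be the number of primes above $\ell$ in the
cyclotomic $\Z_2$-extension of $\Q$.

\begin{mthm} \label{mt2}
Suppose that $E$ has a minimal equation of the form (\ref{eq:E}) and that
$N$ has at least three prime factors, counted with multiplicity. Then
$$\mu(\cL_E)=0, \qquad
\lambda(\cL_E) = \sum_{\ell \mid N} \ord_\ell(N)\, s_\ell - 2.$$
\end{mthm}

When $L(E,1) \neq 0$ the conjecture of \cite{MTT} reduces to the classical
one, and in analytic rank one it is governed by Perrin-Riou's formula
\cite{PR}. In higher rank Kato \cite{Kato} proved that the order of vanishing
is at least $r$. Equality has been checked by computation for many individual
curves (see \cite{SW,Banwait}), but as far as we know it has not been proved
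for any infinite set of curves of rank at least two, at any prime. That the
algebraic ranks $2$, $3$ and $4$ occur infinitely often is a recent theorem of
Zywina \cite{Z1,Z2}. We follow him in performing a $2$-isogeny descent on
fibers whose bad primes form a prescribed pattern. The corresponding question
for the complex $L$-function is open; under the Riemann hypothesis Naccarato
\cite{Nac} finds infinitely many curves of analytic rank $2$ or $4$.

Theorem~\ref{mt2} is an instance of the principle of Greenberg and Vatsal
\cite{GV} that a $\lambda$-invariant is the sum of a residual term and of
local terms at the bad primes. For odd Eisenstein primes this rests on
congruences for modular symbols going back to Mazur \cite{Mazur}. At $p=2$,
Greenberg \cite[Proposition 5.14]{Greenberg} showed that the algebraic
$\mu$-invariant of (\ref{eq:E}) vanishes, and Matsuno \cite{Matsuno}
studied the variation of $\lambda$ under quadratic twists.

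The main obstacle at $p=2$ is that multiplicity one is not available to turn
a congruence of Hecke eigenvalues into a congruence of modular symbols. In
Section~\ref{s1} we show instead that $x$ divided by a suitable eta quotient
has a square root with integral $q$-expansion, and we apply the unbounded
denominators theorem \cite{CDT}. (Chi, Liu and Nie \cite{CLN}, adapting an
argument of Yin, have applied that theorem to modular parametrizations in
their work on the Manin constant.)

Since every bad prime increases $\lambda$, we then need curves with many
points and few bad primes. In Section~\ref{s2} we construct infinitely many
with $\lambda=r+1$. In Section~\ref{s3} we compute their ranks and the
valuations of their regulators, and we locate the one remaining zero of
$\cL_E$.

\section{Eisenstein congruences} \label{s1}

Fix embeddings of $\bar\Q$ into $\C$ and $\bar\Q_2$, and let $v$ be the
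$2$-adic valuation with $v(2)=1$. In this section $E$ is as in
Theorem~\ref{mt2}. Its discriminant $b^2(a^2-64b)$ is odd and negative. The
point $P_0=(0,0)$ has order two and non-zero reduction modulo $2$, so $E$ is
ordinary at $2$. With $Y=2y+x$ we have
\begin{equation} \label{eq:law}
Y^2=4x^3+ax^2+4bx, \qquad x(P+P_0)=\frac{b}{x}, \qquad
x(2P)=\Bigl(\frac{x^2-b}{Y}\Bigr)^2.
\end{equation}

\subsection{The $2$-adic $L$-function} \label{s11}

Let $\sum a_nq^n$, $q=e^{2\pi i\tau}$, be the newform of $E$ and set
$z(\tau)=\sum a_nq^n/n$. This function extends to the cusps, and for
$\gamma \in \Gamma_0(N)$ the difference $z_\gamma=z(\gamma\tau)-z(\tau)$ is
constant. Let $\Lambda_E$ be the period lattice of $dx/Y$. As the discriminant
is negative,
$$\Lambda_E=\Z\Omega+\Z\tfrac{\Omega+i\Omega'}{2}$$
with $\Omega,\Omega'>0$, and $\Omega$ is the real period of $E$. For
$t \in \Q$ the number $[t]=\re z(t)/\Omega$ is rational, and $[-t]=[t]$. The
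series $\cL_E \in \Z_2[[T]] \otimes \Q$ is characterized by
\begin{equation} \label{eq:interp}
\cL_E(\chi(5)-1)=\alpha^{-k}\sum_{c \bmod 2^k}\chi(c)\,[c/2^k]
\end{equation}
for even characters $\chi$ of conductor $2^k \geq 8$. Its invariants
$\mu \in \Z$ and $\lambda$ are defined by writing it as the product of
$2^\mu$, a unit and a distinguished polynomial of degree $\lambda$.

\subsection{Modular units} \label{s12}

Write $N=\ell_1\ell_2\ell_3\cdots$ as a product of primes, not necessarily
distinct, and define integers $\beta_d$ by
$$\sum_{d \mid N}\beta_d d^{-s}
=(\ell_1-\ell_1^{-s})(1-\ell_2^{1-s})\prod_{i \geq 3}(1-\ell_i^{-s}).$$
Taking $s=-1,0,1$ gives $\sum \beta_d d=\sum \beta_d=\sum \beta_d/d=0$. Thus
$$U(\tau)=\prod_{d \mid N}\eta(d\tau)^{\beta_d} \in 1+q\Z[[q]]$$
is a modular function for a congruence subgroup. We have
$$\log U=-\sum \frac{\tilde a_n}{n}q^n, \qquad
\sum \tilde a_n n^{-s}=\zeta(s)\zeta(s-1)\sum_d \beta_d d^{1-s}.$$
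The series $\sum \tilde a_nq^n$ is a holomorphic Eisenstein series of weight
two on $\Gamma_0(N)$. It vanishes at $\infty$ and, since
$\sum\beta_d/d=0$, at every cusp $c/2^k$. Hence
$\Phi=\frac{1}{2\pi i}\log U$ extends to these cusps, and
$\Phi_\gamma=\Phi(\gamma\tau)-\Phi(\tau)$ is constant for
$\gamma \in \Gamma_0(N)$.

\begin{lemma} \label{lemma:eis}
Let $\chi$ be an even character of conductor $2^k$ and set $\zeta=\chi(5)$.
For $k$ large, the sum $\sum \chi(c)\Phi(c/2^k)$ over the residues
$c \equiv 1 \pmod 4$ modulo $2^k$ is algebraic, of valuation
$$\Bigl(\sum_i s_{\ell_i}-2\Bigr)v(\zeta-1).$$
\end{lemma}
\begin{proof}
For any character $\psi$ of conductor $2^k$, with Gauss sum $G(\psi)$, the
usual Mellin transform gives
$$\sum_{c \bmod 2^k}\psi(c)\Phi(c/2^k)
=-\frac{G(\psi)}{2\pi i}\,L(\bar\psi,1)L(\bar\psi,0)
\sum_d\beta_d\bar\psi(d).$$
This vanishes for $\psi=\chi$. Now let $\psi$ be the odd character which
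agrees with $\chi$ on $1+4\Z$. Then $L(\bar\psi,0)=-B_{1,\bar\psi}$ and
$G(\psi)L(\bar\psi,1)=-\pi iB_{1,\psi}$. Averaging over $\chi$ and $\psi$,
the sum in the lemma equals
$$-\tfrac14B_{1,\psi}B_{1,\bar\psi}\sum_d\beta_d\bar\psi(d).$$

From $\psi(c+2^{k-1})=\psi(-c)=-\psi(c)$ one finds that
$B_{1,\psi}=-\sum_{0<c<2^{k-2}}\psi(c)$. The non-zero terms represent each
class of $\langle\zeta\rangle/\{\pm1\}$ once, so
$$B_{1,\psi} \equiv \sum_{0 \leq j<2^{k-3}}\zeta^j=\frac{2}{1-\zeta}\pmod 2.$$
Thus $B_{1,\psi}$ and $B_{1,\bar\psi}$ have valuation $1-v(\zeta-1)$.
Finally, $\sum\beta_d\bar\psi(d) \equiv \prod_i(1-\bar\psi(\ell_i))$ modulo
$2$, and $\pm\bar\psi(\ell)$ is an odd power of $\zeta^{s_\ell}$. For large
$k$ the last product therefore has valuation
$\sum_i s_{\ell_i}v(\zeta-1)<1$.
\end{proof}

\subsection{Square roots} \label{s13}

Regarded as a function on $\C/\Lambda_E$, the coordinate $x$ has a double pole
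at $0$ and a double zero at $\Omega/2$. It is therefore the square of an odd
meromorphic function $S(z)=z^{-1}+\cdots$ on $\C$. The period lattice of $S$
is $\Z\Omega+2\Lambda_E$, which is to say that
\begin{equation} \label{eq:sign}
S(z+w)=(-1)^{2\re(w)/\Omega}S(z) \qquad (w \in \Lambda_E).
\end{equation}
Set $g(\tau)=S(z(\tau))\,e^{-\pi i\Phi(\tau)}$, so that $g^2=x/U$.

Let $\xi=-x/y$ be the parameter on the formal group $\Eh$. Honda's theorem
\cite{Honda} states that, for a minimal equation, $\Eh$ is strictly isomorphic
over $\Z$ to the formal group with logarithm $\sum a_nq^n/n$. That is,
$\xi(z(\tau)) \in q+q^2\Z[[q]]$.

\begin{proposition} \label{prop:int}
The $q$-expansion of $g$ has integer coefficients.
\end{proposition}
\begin{proof}
By Honda's theorem $(qg)^2 \in 1+q\Z[[q]]$, so the coefficients lie in
$\Z[\frac12]$. It remains to prove that they are $2$-integral.

Let $\cO$ be the completion of the maximal unramified extension of $\Z_2$, with
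Frobenius $\varphi$. Since $\Eh$ has height one, there is an isomorphism
$\theta$ from $\Eh$ to the formal multiplicative group over $\cO$. We write it as
$$\theta=\exp(\kappa z)=1+\kappa\xi+\cdots \in \cO[[\xi]], \qquad
\kappa \in \cO^\times.$$
Multiplication by $2$ on $\Eh$ defines a quadratic extension of the fraction
field of $\cO[[\xi]]$. In this extension $\theta$ becomes a square, and so
does $x$, by (\ref{eq:law}). Neither $\theta$ nor $\xi^2x=1-\xi+\cdots$ is a
square in the normal ring $\cO[[\xi]]$, as their linear coefficients are
units. By Kummer theory $\xi^2x/\theta$ is a square in $\cO[[\xi]]$. It thus
suffices to show that $\theta/U$, as a series in $q$, is a square in
$\cO[[q]]$.

Dwork's lemma states that $F \in 1+q\cO[\frac12][[q]]$ has coefficients in
$\cO$ if and only if
$$\cD F:=\log F(q)-\tfrac12\log F^\varphi(q^2)$$
does. So we must show that $\cD\theta \equiv \cD U \pmod 2$.

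The coefficient of $q^n$ in $\cD\theta$ is
$(\kappa a_n-\kappa^\varphi a_{n/2})/n$, where $a_{n/2}=0$ for odd $n$, and
it lies in $\cO$. The $a_{2^j}$ are units satisfying
$a_{2^j}=\alpha a_{2^{j-1}}+(2/\alpha)^j$. Taking $n=2^j$ with
$j \to \infty$ gives $\kappa^\varphi=\alpha\kappa$. In particular
$\kappa^2 \equiv \kappa$, so $\kappa \equiv 1 \pmod 2$. For $n=2^jn'$ with
$n'$ odd, the coefficient of $q^n$ in $\cD\theta$ is therefore
$$\kappa\alpha^{-j}a_{n'}/n' \equiv a_{n'} \pmod 2,$$
while that in $\cD U$ is $-(\tilde a_n-\tilde a_{n/2})/n=-\tilde a_{n'}/n'$.

Since $E$ has a rational point of order two, $a_\ell$ is even at every good
odd prime. Moreover the Galois group acts on the $2$-adic Tate module through
a pro-$2$ group, so $\ord_\ell(N)=2$ at every additive prime. Hence both
$\sum a_nn^{-s}$ and $\sum\tilde a_nn^{-s}$, restricted to odd $n$, are
congruent coefficientwise modulo $2$ to
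$$\prod_{\ell \neq 2}(1-\ell^{-s})^{\ord_\ell(N)-2}. \qedhere$$
\end{proof}

The theorem of Calegari, Dimitrov and Tang \cite[Theorem 1.0.1]{CDT} states
that a modular form for a finite index subgroup of $\mathrm{SL}_2(\Z)$ whose
$q$-expansion has integer coefficients is modular for a congruence subgroup.

\begin{corollary} \label{cor:cong}
There is a multiple $M$ of $4N$ such that
$2\re(z_\gamma)/\Omega-\Phi_\gamma \in 2\Z$ for all $\gamma \in \Gamma(M)$.
\end{corollary}
\begin{proof}
For some integer $c \neq 0$ the map $\tau \mapsto cz(\tau)$ is a modular
parametrization $X_0(N) \to E$ over $\Q$. It follows that $g$ is a meromorphic
modular function for a subgroup of finite index. Its poles in the upper half
plane map to the origin of $E$, so they have algebraic $j$-invariants. We can
thus make $g$ into a holomorphic modular form by multiplying it by a non-zero
element of $\Z[j]$ and a power of $\eta^{24}$. By Proposition~\ref{prop:int}
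and \cite{CDT}, $g$ is invariant under some $\Gamma(M)$. We may suppose that
$4N \mid M$ and that $U$ is invariant as well. For $\gamma \in \Gamma(M)$ we
then have $\Phi_\gamma \in \Z$ and $S(z+z_\gamma)=(-1)^{\Phi_\gamma}S(z)$
identically in $z$. This forces $z_\gamma \in \Lambda_E$, and we conclude by
(\ref{eq:sign}).
\end{proof}

\subsection{Iwasawa invariants} \label{s14}

\begin{proof}[Proof of Theorem~\ref{mt2}]
Let $j=v(M)$, let $k>j$, and for odd $c$ put
$f(c)=2[c/2^k]-\Phi(c/2^k)$; this depends only on $c$ modulo $2^k$. Suppose
that $c' \equiv c \pmod{2^j}$. After changing $c'$ by a multiple of $2^k$ we
have $c' \equiv c \pmod M$, so that the cusps $c/2^k$ and $c'/2^k$ are
equivalent under $\Gamma(M)$. By Corollary~\ref{cor:cong},
$f(c')-f(c) \in 2\Z$.

An even character $\chi$ of conductor $2^k$ sums to zero on each residue class
modulo $2^j$. With $\zeta=\chi(5)$, formula (\ref{eq:interp}) therefore gives
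$$\alpha^k\cL_E(\zeta-1)=\sum_{c \equiv 1 \,(4)}\chi(c)\cdot2[c/2^k]
\equiv \sum_{c \equiv 1 \,(4)}\chi(c)\Phi(c/2^k) \pmod 2.$$
For large $k$ the right side has valuation
$(\sum_i s_{\ell_i}-2)v(\zeta-1)<1$ by Lemma~\ref{lemma:eis}, and the left
side has valuation $\mu+\lambda v(\zeta-1)$. These agree for all large $k$,
which proves the theorem.
\end{proof}

\section{Families of curves} \label{s2}

We now look for curves (\ref{eq:E}) whose rank is almost as large as
Theorem~\ref{mt2} permits. They will be fibers of elliptic surfaces on which
every singular fiber lies over a rational point.

\subsection{Elliptic surfaces} \label{s21}

Let $t,u_1,\ldots,u_4$ be variables and let $e_1,\ldots,e_4$ be the elementary
symmetric functions of the $u_i^2$. Set
$$\Pi=u_1u_2u_3u_4, \qquad \rho=e_1^2-4e_2, \qquad
d_j=2(u_1^2+u_j^2)-e_1 \quad (j=2,3,4),$$
$$A=d_2d_3d_4-e_1t, \qquad B=t(t-\rho+8\Pi)(t-\rho-8\Pi).$$
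The classical formulas for the resolvent cubic of $\prod(X-u_i^2)$ read
\begin{equation} \label{eq:res}
d_2d_3d_4=e_1\rho+8e_3, \qquad A^2-B=(d_2^2-t)(d_3^2-t)(d_4^2-t).
\end{equation}
In particular $A$ and $B$ are invariant under permutations and sign changes
of the $u_i$. Consider the curves
$$\cE: y^2=x^3+2Ax^2+Bx, \qquad \cE': y^2=x\bigl((x-2A)^2-4B\bigr),$$
and the $2$-isogeny $\hat\phi:\cE' \to \cE$, whose $x$-coordinate is
$(y/2x)^2$. Put
$$W_i=t-\rho+8u_i^4-4e_1u_i^2, \qquad
K(X,X')=t-\rho+4XX'(e_1-2X^2-2XX'-2X'^2).$$

\begin{lemma} \label{lemma:pts}
The following hold over $\Q(t,u_1,\ldots,u_4)$.
\begin{enumerate}
\item The points $Q_i=(4u_i^2t,\,2u_itW_i)$ lie on $\cE$, and for $i \neq j$
$$x(Q_i \pm Q_j)=\Bigl(\frac{K(u_i,\pm u_j)}{2(u_i \pm u_j)}\Bigr)^2.$$
\item For $j=2,3,4$ there is a point $R_j$ of $\cE'$ with
$\hat\phi(R_j)=Q_1+Q_j$ and $x(R_j)=4(u_1+u_j)^2(d_j^2-t)$.
\item There is a point $Q'$ of $\cE$ with $2Q' \in \sum\Z Q_i$ and
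$$x(Q')=(u_1+u_2+u_3+u_4)^2(t-\rho+8\Pi).$$
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{eq:res}),
$$(t-\rho+8X^2-4e_1X)^2-(16tX^2+8AX+B/t)=64\prod_i(X-u_i^2).$$
Taking $X=u_i^2$ shows that $Q_i \in \cE$. The line through $Q_i$ and $Q_j$
meets $x=0$ at
$$y=\frac{2u_iu_jt\,(u_jW_i-u_iW_j)}{u_j^2-u_i^2}
=\frac{2u_iu_jt\,K(u_i,u_j)}{u_i+u_j},$$
and the square of this is $x(Q_i)x(Q_j)x(Q_i+Q_j)$. Changing the sign of
$u_j$ changes that of $Q_j$, so (1) follows.

For the rest put $s=t-d_2^2$ and
$$\delta_1=d_2, \qquad \delta_2=2(u_1u_2+u_3u_4), \qquad
\delta_3=2(u_1u_2-u_3u_4),$$
and let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of
the $\delta_i$. From $d_2^2=\rho+4u_1^2u_2^2+4u_3^2u_4^2$ and
$d_3d_4=e_1d_2-\delta_2\delta_3$ we obtain
$$A=-e_1s-\sigma_3, \qquad B=\prod_i(s+\delta_i^2), \qquad
K(u_1,u_2)=s-\sigma_2,$$
$$K(u_1,-u_2)=s+\delta_1\delta_2+\delta_1\delta_3-\delta_2\delta_3, \qquad
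K(u_3,u_4)=s+\delta_1\delta_2-\delta_1\delta_3+\delta_2\delta_3.$$
With $w=u_1+u_2$ we have $2w^2=e_1+\sigma_1$, so that
$$B=s(s-\sigma_2)^2+(\sigma_1s-\sigma_3)^2=sK(u_1,u_2)^2+(A+2w^2s)^2.$$
This says that $(-4w^2s,\,4wsK(u_1,u_2))$ lies on $\cE'$. By (1) its image is
$\pm(Q_1+Q_2)$. This proves (2) for $j=2$, and the other cases follow by
symmetry.

Finally set $t'=t-\rho+8\Pi$ and
$$2u_1',\,2u_2'=(u_1+u_2)\pm(u_3+u_4), \qquad
2u_3',\,2u_4'=(u_1-u_2)\pm(u_3-u_4).$$
The substitution $(t,u) \mapsto (t',u')$ fixes $e_1$, $s$ and $\delta_3$ and
interchanges $\delta_1$ and $\delta_2$. It therefore fixes $\cE$ and yields
new points $Q_i'$. Since $u_1'+u_2'=u_1+u_2$ and $u_1'-u_2'=u_3+u_4$, the
formulas for $K$ show that $Q_1'+Q_2'=\pm(Q_1+Q_2)$ and
$Q_1'-Q_2'=\pm(Q_3+Q_4)$. We take $Q'=Q_1'$.
\end{proof}

These points and relations specialize to every smooth fiber.

\subsection{Admissible pairs} \label{s22}

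Fix $r \in \{2,3,4\}$. For odd positive integers $m,n$ we specialize to
$$t=256m, \qquad (u_1,u_2,u_3,u_4)=(n,3n,64n,128n),$$
except that we set $u_i=0$ for $i>r$. In every case
\begin{equation} \label{eq:cong}
e_1 \equiv d_2 \equiv 10n^2, \quad d_3 \equiv d_4 \equiv -8n^2, \quad
\rho \equiv 64n^4, \quad \Pi \equiv 0 \pmod{2^{12}}.
\end{equation}
Define
$$\ell_\pm=\frac{t-\rho \pm 8\Pi}{64}, \qquad p_2=\frac{t-d_2^2}{4}, \qquad
p_3=\frac{t-d_3^2}{64}, \qquad p_4=\frac{t-d_4^2}{64}.$$
Then $p_2$ has the form $64m-cn^4$ and the others have the form $4m-cn^4$,
with the following values of $c$.
$$\begin{array}{c|ccccc}
r & \ell_+ & \ell_- & p_2 & p_3 & p_4 \\ \hline
2 & 1 & 1 & 5^2 & 1 & 1 \\
3 & 255\cdot1023 & 255\cdot1023 & 2043^2 & 511^2 & 513^2 \\
4 & 255\cdot9215 & 1023\cdot2303 & 10235^2 & 1537^2 & 1535^2
\end{array}$$
Let $L_1=m,L_2,\ldots,L_k$ be the distinct polynomials among
$m,\ell_\pm,p_2,p_3,p_4$; thus $k=3,5,6$ for $r=2,3,4$.

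\begin{defn}
The pair $(m,n)$ is {\it admissible} if $m \equiv 3 \pmod 8$, if $n$ is odd and
divisible by every odd prime up to $131$, and if the $L_i(m,n)$ are distinct
positive primes.
\end{defn}

Let $(m,n)$ be admissible. A prime factor of $n$ dividing one of the $L_i$
would divide them all, so the $L_i$ are prime to $n$. The table gives
\begin{equation} \label{eq:16}
\ell_\pm \equiv p_3 \equiv p_4 \equiv 11, \qquad p_2 \equiv 7 \pmod{16}.
\end{equation}
Substituting $(2^{10}x,2^{14}Y)$ for $(x,y)$ turns $\cE$ into a curve
$E=E_{m,n}$ of the form (\ref{eq:E}). Indeed, by (\ref{eq:res}) and
(\ref{eq:cong}),
$$a=\frac{A}{2^7} \equiv 5n^6-20mn^2 \equiv 1 \pmod 8,$$
$$b=\frac{B}{2^{20}}=m\ell_+\ell_-, \qquad D:=a^2-64b=-p_2p_3p_4.$$
From now on coordinates on $E$ refer to this equation.

\begin{proposition} \label{prop:local}
Let $(m,n)$ be admissible. Then $E(\F_2) \cong \Z/4\Z$,
$E(\Q)[2^\infty]=\langle P_0\rangle$ and $\prod c_\ell=8$. Moreover
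$\mu(\cL_E)=0$ and $\lambda(\cL_E)=r+1$.
\end{proposition}
\begin{proof}
The reduction modulo $2$ is $y^2+xy=x^3+x$, which has four points, only one of
them of order two. As $D<0$, the only rational point of order two is $P_0$. It
is not divisible by two, because $b$ is not a square.

The discriminant $b^2D$ is free of twelfth powers, so the equation is minimal.
A prime dividing just one of $b$ and $D$ is multiplicative. Thus $m$ has type
$\mathrm{I}_2$ and each $p_j \nmid b$ has type $\mathrm{I}_1$. It remains to
see that $\ell_+$ and $\ell_-$ together contribute $4$ to $\prod c_\ell$.

If $r=4$, both have type $\mathrm{I}_2$. If $r=3$, then $\ell=\ell_\pm$ has
type $\mathrm{I}_4$. Substituting $x(Q')=(17n)^2\ell$ in
$(Y/x)^2=4x+a+4b/x$ shows that $a$ is a square modulo $\ell$, so the reduction
is split. If $r=2$, then $a=-5n^2\ell$ and $b=m\ell^2$, so $\ell$ has type
$\mathrm{I}_0^*$. The associated cubic $X(4X^2-5n^2X+4m)$ splits modulo $\ell$,
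since $25n^4-64m \equiv 9n^4$. In both cases $c_\ell=4$.

By (\ref{eq:16}) we have $s_{p_2}=2$, and $s_\ell=1$ at every other bad prime.
As $N$ has $r+2$ prime factors counted with multiplicity, the last assertion
follows from Theorem~\ref{mt2}.
\end{proof}

\subsection{Existence of admissible pairs} \label{s23}

The theorem of Tao and Ziegler \cite{TZ} on polynomial patterns in the primes
requires $m$ to have coefficient one in every $L_i$. We therefore use the
method of Matthiesen, Ter\"av\"ainen and Wang \cite{MTW}, which needs two
estimates involving the Gowers norms $U^s$.

Let $\Lambda$ be the von Mangoldt function. For $X$ large let $W$ be the
product of the primes less than $w=\exp((\log X)^{1/10})$, and let $\Lambda_W$
be $W/\phi(W)$ times the indicator function of the integers prime to $W$. Then
for all $s$ and $C$
\begin{equation} \label{eq:leng}
\|\Lambda-\Lambda_W\|_{U^s[1,X]} \ll_{s,C} (\log X)^{-C}.
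\end{equation}
This is Leng's estimate \cite[Theorem 6]{Leng}, with the contribution of a
Siegel zero bounded by \cite[Theorem 2.5]{TT} and Siegel's theorem.

Next let $b_1,\ldots,b_k$ be distinct integers and let $C$ be large. By
Peluse's theorem \cite{Peluse}, in the form \cite[Proposition 3.1]{MTW}, there
are $s \geq 2$ and $\epsilon>0$ such that
\begin{equation} \label{eq:pel}
\frac{1}{Z^5}\Bigl|\sum_{x \in \Z}\sum_{1 \leq n \leq Z}\vartheta(n)
\prod_if_i(x-b_in^4)\Bigr| \ll
\Bigl(Z^{-1}+\min_i\|f_i\|_{U^s[-CZ^4,CZ^4]}\Bigr)^\epsilon
\end{equation}
whenever $\vartheta$ and the $f_i$ are bounded by one and the $f_i$ are
supported in $[-CZ^4,CZ^4]$. (The statement in \cite{MTW} singles out one
$f_i$; translating $x$ gives the others.)

\begin{proposition} \label{prop:primes}
For each $r$ there are admissible pairs with $m$ arbitrarily large.
\end{proposition}
\begin{proof}
Let $Z$ be large and let $X=C_0Z^4$. We choose the constant $C_0$ so that for
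every $n \leq Z$ all the $L_i$ lie in $[1,X]$ for $m$ in some interval of
length $Z^4$. For functions $F_i$ on $[1,X]$, extended by zero, put
$$\Sigma(F_1,\ldots,F_k)=\sum_{n \leq Z}\sum_m\prod_iF_i(L_i(m,n)),$$
where $m$ and $n$ are subject to the congruences in the definition of
admissibility.

With $x=64m$ we have $L_i=(x-b_in^4)/h_i$, where $h_i \in \{1,16,64\}$. The
table shows that the integers $b_i$ are distinct. Let $f_i(y)=F_i(y/h_i)$ if
$h_i \mid y$ and $f_i(y)=0$ otherwise. Since $h_1=64$, the function $f_1$
enforces $64 \mid x$. Dilation does not change the unnormalized Gowers norms on
$\Z$. The congruence on $m$ can be detected by additive characters; we absorb
these in $f_1$, which again does not change the norms. The congruences on $n$
go into $\vartheta$. We may thus apply (\ref{eq:pel}), after dividing each
$F_i$ by $\log X$. Replacing $\Lambda$ by $\Lambda_W$ one entry at a time and
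using (\ref{eq:leng}), we find that
$$\Sigma(\Lambda,\ldots,\Lambda)=\Sigma(\Lambda_W,\ldots,\Lambda_W)+o(Z^5).$$

Fix $n$. The $L_i$ are odd. For an odd prime $\ell$ the product $\prod L_i$
vanishes on at most $k \leq 6$ classes of $m$ modulo $\ell$, and on just one
if $\ell$ is $3$ or $5$, as then $\ell \mid n$. By the fundamental lemma of the
sieve, $\prod L_i$ is prime to $W$ for $\gg Z^4(\log w)^{-k}$ of the relevant
$m$, uniformly in $n$. Since $W/\phi(W) \gg \log w$, we get
$\Sigma(\Lambda,\ldots,\Lambda) \gg Z^5$. The pairs for which $m \leq Z$, or
two $L_i$ coincide, or some $L_i$ is a higher power of a prime, contribute
$O(Z^3(\log Z)^k)$.
\end{proof}

\section{Leading terms} \label{s3}

In this section $(m,n)$ is admissible and $E=E_{m,n}$.

\subsection{Descent} \label{s31}

\begin{proposition} \label{prop:descent}
The group $E(\Q)$ has rank $r$, and $\Sha(E)[2^\infty]=0$. The subgroup
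generated by $P_0,Q_1,\ldots,Q_r$ has index twice an odd number.
\end{proposition}
\begin{proof}
The isogenous curve is $E': y^2=x((x-a)^2-64b)$. The $x$-coordinates on $E$ and
$E'$ differ from those on $\cE$ and $\cE'$ by square factors. They induce the
usual injections
$$\delta:E(\Q)/\hat\phi E'(\Q) \to \Q^\times/\Q^{\times2}, \qquad
\delta':E'(\Q)/\phi E(\Q) \to \Q^\times/\Q^{\times2},$$
where $\phi$ is dual to $\hat\phi$. The points $(0,0)$ map to $b$ and $D$
respectively. The corresponding Selmer groups consist of classes of divisors
of $2b$ and of $D$; see \cite[X.4]{Silverman}.

On $E(\mathbf{R})$ we have $x \geq 0$, as $D<0$. On $E(\Q_2)$ the valuation of
$x$ is even if it is negative, and hence by (\ref{eq:law}) also if it is
positive. So the first Selmer group consists of positive divisors of $b$. On
$E'(\Q_2)$ the class of $x$ is that of $(x-a)^2-64b$, which is a square unless
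$x \equiv a \equiv 1 \pmod 4$. So the second consists of divisors of $D$
congruent to $1$ modulo $4$.

Both bounds are attained by rational points, since by Lemma~\ref{lemma:pts}
$$\delta(Q_1)=m, \qquad \delta(Q')=\ell_+, \qquad \delta(P_0)=b, \qquad
\delta'(R_j)=-p_j.$$
Therefore $\Sha(E)[\phi]=\Sha(E')[\hat\phi]=0$, and $\Sha(E)[2]=0$. The rank
is $\omega(b)+\omega(D)-2=r$, where $\omega$ counts distinct prime factors.

Let $H=\langle P_0,Q_1,\ldots,Q_r\rangle$, and note that $Q_i=P_0$ for $i>r$.
Since $\hat\phi(R_j) \in H$, the group $H+\Z Q'$ surjects onto
$E(\Q)/2E(\Q)$, and so has finite odd index. Finally $2Q' \in H$, whereas
$Q' \notin H$ because $\ell_+$ does not lie in
$\delta(H)=\langle m,b\rangle$.
\end{proof}

\subsection{Local heights} \label{s32}

Let $\log$ now denote the $2$-adic logarithm with $\log 2=0$. It takes
$\Q_2^\times$ to $4\Z_2$ and is an isometry on $1+4\Z_2$. For $k \geq 1$ let
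$\Eh_k \subseteq E(\Q_2)$ be the subgroup of the formal group on which
$v(\xi) \geq k$, or equivalently $v(x) \leq -2k$.

We recall the canonical height of Mazur and Tate \cite{MT1,MT2}, normalized as
in \cite[(4.1)]{SW}. At $p=2$ it is the square of their sigma function which
is integral; we have $x\sigma^2 \in 1+\xi^2\Z_2[[\xi]]$. The local height
$h_2$ is defined on the non-zero points of $E(\Q_2)$, equals $-\log\sigma^2$
on $\Eh_1$, and satisfies
\begin{align}
h_2(P+Q)+h_2(P-Q)&=2h_2(P)+2h_2(Q)-2\log(x(P)-x(Q)), \label{eq:par} \\
h_2(2P)&=4h_2(P)-2\log Y(P) \label{eq:dup}
\end{align}
whenever the terms are defined. The global height is
$$h(P)=\langle P,P\rangle=h_2(P)+\sum_{\ell \neq 2}i_\ell(P)\log\ell.$$
Here $i_\ell(P)=\max(0,-\ord_\ell x(P))$ if $P$ has non-singular reduction at
$\ell$, and $i_\ell(P)=-\frac12$ if $P$ has singular reduction at a prime of
type $\mathrm{I}_2$.

\begin{lemma} \label{lemma:h}
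Let $P \in E(\Q_2)$ be non-zero.
\begin{enumerate}
\item If $P \in \Eh_k$, then $h_2(P) \equiv \log x(P) \pmod{4^k}$.
\item If $P \in P_0+\Eh_k$, then $h_2(P) \equiv \frac12\log b \pmod{4^k}$.
\item If $x(P)$ is a unit, then $h_2(P) \in \frac12\Z_2$. If also
$P' \in P+\Eh_k$ with $k \geq 2$, then
$$h_2(P')-h_2(P) \equiv \tfrac12\log\bigl(Y(P')/Y(P)\bigr) \pmod{2^k},$$
and both sides lie in $2^{k-1}\Z_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\varepsilon=-\log(x\sigma^2)$ on $\Eh_1$. As $x\sigma^2$ has no linear
term, $\varepsilon(\Eh_k) \subseteq 4^k\Z_2$, and the values of $\varepsilon$
on a coset of $\Eh_{k+1}$ are congruent modulo $2^{k+2}$. The first fact is
(1).

By (\ref{eq:par}), $h_2(P+P_0)=h_2(P)+h_2(P_0)-\log x(P)$. Applying this twice
gives $2h_2(P_0)=\log b$. Hence $h_2(P+P_0)=\frac12\log b+\varepsilon(P)$ for
$P \in \Eh_1$, which gives (2).

In (3) the reduction of $P$ has order four, so $2P \in P_0+\Eh_1$. By
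(\ref{eq:dup}),
$$4h_2(P)=\tfrac12\log b+\varepsilon(2P+P_0)+2\log Y(P) \in 2\Z_2.$$
It remains to note that $2P'-2P \in \Eh_{k+1}$ and that $Y(P)$ and $Y(P')$ are
units which are congruent modulo $2^k$.
\end{proof}

\subsection{Regulators} \label{s33}

\begin{proposition} \label{prop:reg}
We have $v(\Reg_2(E))=2r-4$.
\end{proposition}
\begin{proof}
Let $i,j \leq r$ be distinct. By Lemma~\ref{lemma:pts},
$$x(Q_i)=u_i^2m, \qquad Y(Q_i)=\frac{u_imW_i}{32}, \qquad
x(Q_i \pm Q_j)=\Bigl(\frac{K(u_i,\pm u_j)}{64(u_i \pm u_j)}\Bigr)^2.$$
Modulo a prime dividing $b$ the singular point is $(0,0)$, and the other bad
primes have type $\mathrm{I}_1$. So $Q_i$ has singular reduction only at $m$,
and $Q_i \pm Q_j$ has non-singular reduction everywhere. By the condition on
$n$, every odd prime factor of $u_i \pm u_j$ divides $n$. It therefore does not
divide $K(u_i,\pm u_j)$, which is congruent to $256m$ modulo $n$. Hence
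\begin{equation} \label{eq:glob}
\begin{aligned}
h(Q_i)&=h_2(Q_i)-\tfrac12\log m, \\
h(Q_i \pm Q_j)&=h_2(Q_i \pm Q_j)+2\log(u_i \pm u_j).
\end{aligned}
\end{equation}
By Lemma~\ref{lemma:h}(1) it follows that
\begin{equation} \label{eq:K}
h(Q_i \pm Q_j) \equiv 2\log K(u_i,\pm u_j) \pmod{4^k} \quad
\text{if } Q_i \pm Q_j \in \Eh_k.
\end{equation}

Put $R=Q_2-Q_1$. By (\ref{eq:cong}),
$K(u_2,-u_1) \equiv 16(16m-n^4) \pmod{2^{12}}$. Thus $v(x(R))=-6$ and
$R \in \Eh_3$. As $16m-n^4 \equiv -1 \pmod{16}$, formula (\ref{eq:K}) gives
$$h(R) \in 32\Z_2.$$
Again by (\ref{eq:cong}),
$$Y(Q_1) \equiv mn(8m-3n^4), \qquad Y(Q_2) \equiv 3mn(8m+7n^4) \pmod{2^7},$$
so that $Y(Q_2)-Y(Q_1) \equiv 8 \pmod{16}$. By Lemma~\ref{lemma:h}(3) and
(\ref{eq:glob}) we get $h(Q_1) \in \frac12\Z_2$ and
$h(Q_2)-h(Q_1) \equiv 4 \pmod 8$. Therefore
$$\langle Q_1,R\rangle=\tfrac12\bigl(h(Q_2)-h(Q_1)-h(R)\bigr)
\equiv 2 \pmod 4.$$

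Now let $3 \leq j \leq r$. Since $v(x(Q_j)) \geq 12$, we have
$Q_j \in P_0+\Eh_6$. By Lemma~\ref{lemma:h}(2), (\ref{eq:glob}) and
(\ref{eq:16}),
$$h(Q_j) \equiv \tfrac12\log(\ell_+\ell_-) \equiv 4 \pmod 8.$$
We claim that
$\langle Q_i,Q_j\rangle=\frac14(h(Q_i+Q_j)-h(Q_i-Q_j))$ lies in $16\Z_2$ for
$i<j$. If $i \leq 2$, the points $Q_i \pm Q_j$ have unit $x$-coordinates and
differ by $2Q_j \in \Eh_7$, while the odd numbers $u_i \pm u_j$ are congruent
modulo $2^7$. The claim then follows from Lemma~\ref{lemma:h}(3) and
(\ref{eq:glob}). If $(i,j)=(3,4)$, both points lie in $\Eh_6$. We have
$K(u_3,\pm u_4) \equiv t-\rho \pmod{2^{15}}$ and $v(t-\rho)=6$, so the claim
follows from (\ref{eq:K}).

It follows that the Gram matrix of the vectors $2Q_1$, $\frac14R$ and
$\frac12Q_j$ ($3 \leq j \leq r$) has entries in $\Z_2$ and is congruent to
$$\begin{pmatrix}0&1\\1&0\end{pmatrix} \oplus I_{r-2}$$
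modulo $2$. These vectors are obtained from $Q_1,\ldots,Q_r$ by a matrix of
determinant $2^{1-r}$. Thus $\det\langle Q_i,Q_j\rangle$ has valuation $2r-2$.
Dividing by the square of the index in Proposition~\ref{prop:descent} gives
the result.
\end{proof}

\subsection{Orders of vanishing} \label{s34}

We need three general results, all of which allow $p=2$. Let $w(E)$ be the
root number. Kato \cite[Theorems 17.4 and 18.4]{Kato} proved that
$\ord_{T=0}\cL_E \geq \rank E(\Q)$. Monsky \cite{Monsky} proved that
$w(E)=(-1)^d$, where $d$ is the corank of the $2^\infty$-Selmer group of $E$.
Finally, by \cite[I.17]{MTT} there is $c \in \Z_2$ such that
\begin{equation} \label{eq:fe}
\cL_E\bigl((1+T)^{-1}-1\bigr)=w(E)(1+T)^c\,\cL_E(T).
\end{equation}

\begin{theorem} \label{t1}
The series $\cL_E$ is the product of $T^r(T+2)$ and a unit of $\Z_2[[T]]$.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:local} and~\ref{prop:descent} and Kato's inequality,
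$\cL_E$ is a unit times $T^r(T-T_0)$ for some $T_0 \in 2\Z_2$. By
Proposition~\ref{prop:descent} and Monsky's theorem $w(E)=(-1)^r$. By
(\ref{eq:fe}) the order of $\cL_E$ at $0$ thus has the parity of $r$, so
$T_0 \neq 0$. The involution $T \mapsto (1+T)^{-1}-1$ permutes the zeros of
$\cL_E$, so it fixes $T_0$. Hence $T_0=-2$.
\end{proof}

\begin{theorem} \label{t2}
With $\Sha(E)[2^\infty]$ in place of $\Sha(E)$, both sides of (\ref{eq:bsd})
have $2$-adic valuation $2r+1$.
\end{theorem}
\begin{proof}
By Theorem~\ref{t1} the left side is a unit times $2(\log 5)^r$, and
$v(\log 5)=2$. On the right, $(1-\alpha)(1-2/\alpha)=\#E(\F_2)=4$ shows that
$(1-\alpha^{-1})^2$ has valuation $4$. By Propositions~\ref{prop:local},
\ref{prop:descent} and~\ref{prop:reg}, the right side has valuation
$4+0+(2r-4)+3-2=2r+1$.
\end{proof}

The curve $E_{m,n}$ has multiplicative reduction at $m$, so $m$ divides the
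denominator of its $j$-invariant. By Proposition~\ref{prop:primes} infinitely
many $j$-invariants occur for each $r$. Together with
Propositions~\ref{prop:descent} and~\ref{prop:reg} and Theorems~\ref{t1}
and~\ref{t2}, this proves Theorem~\ref{mt1}.

\begin{thebibliography}{99}

\bibitem{Banwait} B.~S.~Banwait, {\it Second derivatives of $p$-adic
$L$-functions and the Shafarevich--Tate group of rank-two CM elliptic curves},
arXiv:2609.08431.

\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, {\it The unbounded
denominators conjecture}, J. Amer. Math. Soc. {\bf 38} (2025);
arXiv:2109.09040.

\bibitem{CLN} Z.~Chi, S.~Liu and P.~Nie, {\it On the Manin constant},
arXiv:2610.25672.

\bibitem{Greenberg} R.~Greenberg, {\it Iwasawa theory for elliptic curves},
Lecture Notes in Math. {\bf 1716} (1999), 51--144.

\bibitem{GV} R.~Greenberg and V.~Vatsal, {\it On the Iwasawa invariants of
elliptic curves}, Invent. Math. {\bf 142} (2000), 17--63.

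\bibitem{Honda} T.~Honda, {\it On the theory of commutative formal groups},
J. Math. Soc. Japan {\bf 22} (1970), 213--246.

\bibitem{Kato} K.~Kato, {\it $p$-adic Hodge theory and values of zeta functions
of modular forms}, Ast\'erisque {\bf 295} (2004), 117--290.

\bibitem{Leng} J.~Leng, {\it Efficient equidistribution of nilsequences},
arXiv:2312.10772.

\bibitem{Matsuno} K.~Matsuno, {\it On the $2$-adic Iwasawa invariants of
ordinary elliptic curves}, Int. J. Number Theory {\bf 4} (2008), 403--422.

\bibitem{MTW} L.~Matthiesen, J.~Ter\"av\"ainen and M.~Wang, {\it Quantitative
asymptotics for polynomial patterns in the primes}, arXiv:2405.12190.

\bibitem{Mazur} B.~Mazur, {\it On the arithmetic of special values of $L$
functions}, Invent. Math. {\bf 55} (1979), 207--240.

\bibitem{MT1} B.~Mazur and J.~Tate, {\it Canonical height pairings via
biextensions}, Progr. Math. {\bf 35} (1983), 195--237.

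\bibitem{MT2} B.~Mazur and J.~Tate, {\it The $p$-adic sigma function}, Duke
Math. J. {\bf 62} (1991), 663--688.

\bibitem{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, {\it On $p$-adic analogues
of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. {\bf 84}
(1986), 1--48.

\bibitem{Monsky} P.~Monsky, {\it Generalizing the Birch--Stephens theorem.
I. Modular curves}, Math. Z. {\bf 221} (1996), 415--420.

\bibitem{Nac} F.~Naccarato, {\it On elliptic curves with prescribed analytic
rank at least $2$}, arXiv:2611.21447.

\bibitem{Peluse} S.~Peluse, {\it Bounds for sets without polynomial
progressions}, Forum Math. Pi {\bf 8} (2020), e16.

\bibitem{PR} B.~Perrin-Riou, {\it Points de Heegner et d\'eriv\'ees de
fonctions $L$ $p$-adiques}, Invent. Math. {\bf 89} (1987), 455--510.

\bibitem{Silverman} J.~H.~Silverman, {\it The arithmetic of elliptic curves},
second edition, Springer, 2009.

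\bibitem{SW} W.~Stein and C.~Wuthrich, {\it Algorithms for the arithmetic of
elliptic curves using Iwasawa theory}, Math. Comp. {\bf 82} (2013),
1757--1792.

\bibitem{TT} T.~Tao and J.~Ter\"av\"ainen, {\it Quantitative bounds for Gowers
uniformity of the M\"obius and von Mangoldt functions}, J. Eur. Math. Soc.;
arXiv:2107.02158.

\bibitem{TZ} T.~Tao and T.~Ziegler, {\it Polynomial patterns in the primes},
Forum Math. Pi {\bf 6} (2018), e1.

\bibitem{Z1} D.~Zywina, {\it There are infinitely many elliptic curves over the
rationals of rank $2$}, arXiv:2502.01957.

\bibitem{Z2} D.~Zywina, {\it On the infinitude of elliptic curves over a number
field with prescribed small rank}, arXiv:2602.10865.

\end{thebibliography}

\end{document}
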